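\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mc}{\mathcal}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\les}{\lesssim}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\title[Thermal noise at arbitrary coupling]{A Schr\"odinger Equation with Thermal Noise: Ionization and Return to Equilibrium at Arbitrary Coupling}
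\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{82C10, 81Q10, 35Q41, 46L60}

\begin{document}

\begin{abstract}
We study a Schr\"odinger equation whose potential depends on the quantum noise of a Bose field at positive temperature. We assume that the forces on the field are bounded and that the driven system has no conserved observable. We prove that the Liouvillean has no singular spectrum apart from the equilibrium state. If the partition function of the system is finite, every normal state returns to equilibrium. Otherwise every normal state ionizes.

Neither small coupling nor a Fermi golden rule condition is needed. The result applies to the spin-boson model, to Coulomb atoms, and to the quantum Langevin equation with a large anharmonic term.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\subsection{Statement of the problem}\label{setup}
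We are concerned with the long-time behavior of the equation
\begin{equation}\label{eq}
i\partial_t\psi=\big(K+F(y(t))\big)\psi .
\end{equation}
Here $K$ is the Hamiltonian of a quantum system, $F(b)$ is a bounded self-adjoint operator for each $b\in\R^n$, and $y(t)$ is a noise. The main example is $K+F(b)=-\Delta+V(x,b)$.

If $y(t)$ is a classical Markov process, \eqref{eq} is the linear equation of Pillet \cite{P1,P2} and Beceanu--Soffer \cite{BS}, in which noise of any strength destroys all bound states. In this paper the noise comes from a quantum heat bath, on which the system acts back.

\medskip\noindent\textbf{Assumptions:}
1. The \textbf{Hamiltonian} $K$ is self-adjoint and bounded below on a separable Hilbert space $\K$.

2. The \textbf{noise} is specified by an inverse temperature $0<\beta<\infty$, a nonempty open set $I\subset(0,\infty)$, and a measurable \textbf{spectral density} $\rho$ on $I$ with values in the real symmetric $n\times n$ matrices. We require that $\rho$ be bounded below by a positive constant on each compact subset of $I$, and that
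$$
\int_I(1+u^{-1})\|\rho(u)\|\,du<\infty .
$$
For $n=1$ the first condition holds for any continuous $\rho\ge0$ that is not identically zero, with $I=\{\rho>0\}$. Sharp cutoffs and gaps are allowed. Set
$$
\Sigma=I\cup(-I),\qquad \rho(-u)=-\rho(u),\qquad S(u)=\frac{\rho(u)}{1-e^{-\beta u}} .
$$
Thus $S(u)>0$ and $S(-u)=e^{-\beta u}S(u)$ on $\Sigma$.

We use the Araki--Woods representation \cite{AW} in the form given in \cite{JP1}. Let $\mc F$ be the bosonic Fock space over $\mathfrak h=L^2(\Sigma;\C^n)$, with vacuum $\Omega_R$. Put $L_R=d\Gamma(u)$ and
$$
\phi(h)=a(h)+a^*(h),\quad W(h)=e^{i\phi(h)},\quad h_t=e^{itu}h,\quad h^\dagger(u)=\ov{h(-u)} .
$$
The observables of the bath form the von Neumann algebra
$$
\M_R=\{W(h):h\in\mathfrak k\}'',\qquad \mathfrak k=\{h\in\mathfrak h: h^\dagger=e^{-\beta u/2}h\}.
$$
It is a factor. The vector $\Omega_R$ is cyclic and separating and defines the thermal state $\omega_R$. Its modular operator is $e^{-\beta L_R}$, and its modular conjugation $J_R$ is the second quantization of $\dagger$.

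The noise is $y=(y_1,\dots,y_n)$, where $y_j=\phi(g_j)$ and $g_j=S^{1/2}e_j\in\mathfrak k$. The $y_j$ commute, and $y(t)=e^{itL_R}ye^{-itL_R}$ has covariance $\int_\Sigma e^{-itu}S(u)\,du$.

3. The \textbf{coupling} $F$ is of one of the following two types.

\noindent (L) $F(b)=\sum_j b_jG_j$, where the $G_j$ are bounded and self-adjoint.

\noindent (B) $F(b)=\int e^{i\eta\cdot b}M(\eta)\,\mu(d\eta)$, where $M$ is weakly measurable, $\|M(\eta)\|\le1$, and $\mu$ is a finite positive measure with $\int e^{c|\eta|}d\mu<\infty$ for all $c$. If $I=(0,\infty)$, it is enough that $\int|\eta|^2d\mu<\infty$.

\noindent We absorb $F(0)$ into $K$, so that $F(0)=0$. The two types include the potentials $V_1(x)+bV_2(x)$ and $V(x-b)$, which are the model cases in \cite{BS}.

4. An operator that commutes with every $K+F(b)$ is conserved whatever the noise does. We exclude this.

\begin{assumption}[Nontrivial noise]\label{irr}
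Every bounded operator on $\K$ that commutes with all $e^{itK}$ and all $F(b)$ is a scalar.
\end{assumption}

The observables of the coupled system form the factor $\M=\mc B(\K)\,\ov\otimes\,\M_R$. It acts in standard form on $\HH=\mathfrak S_2(\K)\otimes\mc F$, where $\mathfrak S_2$ is the Hilbert--Schmidt class and $\mc B(\K)$ acts by left multiplication. The conjugation is $J(C\otimes\Xi)=C^*\otimes J_R\Xi$. The \textbf{dynamics} is
$$
\tau_t(A)=e^{itH}Ae^{-itH},\qquad H=H_0+F(y),\qquad H_0=K+L_R ,
$$
and $e^{itL_R}e^{-itH}$ is the propagator of \eqref{eq}. The \textbf{Liouvillean} is
$$
L=L_0+F(y)-JF(y)J,\qquad L_0=K-JKJ+L_R .
$$
The initial state may be any normal state on $\M$, for example the product of an arbitrary density matrix on $\K$ with $\omega_R$.

\subsection{Main results}
Conditions 1--3 are in force throughout.

\begin{theorem}[Main result]\label{main}
Suppose that Assumption \ref{irr} holds.

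\noindent\textup{(i)} If $\tr e^{-\beta K}<\infty$, there is a unique normal $(\tau,\beta)$-KMS state $\omega_\beta$. It is given by a vector $\Omega\in\ker L$, and $L$ is purely absolutely continuous on $\Omega^\perp$. For every normal state $\nu$,
\begin{equation}\label{rte}
\lim_{t\to\pm\infty}\nu(\tau_t(A))=\omega_\beta(A)\qquad\text{for all }A\in\M .
\end{equation}

\noindent\textup{(ii)} If $\tr e^{-\beta K}=\infty$, then $L$ is purely absolutely continuous and there is no stationary normal state. For every normal state $\nu$,
\begin{equation}\label{ion}
\lim_{t\to\pm\infty}\nu(\tau_t(C))=0\qquad\text{for all compact operators $C$ on }\K .
\end{equation}
\end{theorem}

Property \eqref{rte} is called \textbf{return to equilibrium}. For systems with finitely many levels the criterion is exact.

\begin{corollary}\label{spin}
If $\dim\K<\infty$, return to equilibrium holds if and only if Assumption \ref{irr} does. In particular, it holds for the spin-boson model
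$$
K=\Delta\sigma_x+\varepsilon\sigma_z,\qquad F(b)=\lambda b\sigma_z ,
$$
for all real $\Delta\ne0$, $\lambda\neq0$ and $\varepsilon$, all positive temperatures, and all spectral densities as above.
\end{corollary}

This covers $\rho(u)=u^se^{-u/u_c}$ and $\rho(u)=u^s\one_{u<u_c}$ for every $s>0$.

For Schr\"odinger operators, let $\K$ be $L^2(\R^d)$ or, with $d=3N$, its subspace of symmetric or of antisymmetric functions of $N$ particles. In the last two cases all potentials are symmetric, and points that differ by a permutation of the particles are identified.

\begin{corollary}[Thermal ionization]\label{atom}
Let $K=-\Delta+V_0$ with $V_0$ in the Kato class. Suppose that the $G_j$, respectively the $M(\eta)$, are multiplication operators, and that the $F(b)$ are continuous functions of $x$ which together separate points. Then Theorem \ref{main}(ii) applies, and for every normal state $\nu$ and every $R$
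$$
\lim_{t\to\pm\infty}\nu\big(\tau_t(\one_{|x|\le R})\big)=0 .
$$
\end{corollary}

The hypotheses hold, at any nonzero coupling strength, for:\\
$\bullet$ $-\Delta+V(x-b)$, with any real $V\not\equiv0$ for which $|\widehat V(\eta)|\,d\eta$ is a measure as in (B);\\
$\bullet$ the hydrogen atom with the saturated dipole coupling $F(b)=\lambda\, b\cdot x\,(1+|x|^2/\ell^2)^{-1/2}$;\\
$\bullet$ an atom with $N$ spinless electrons and $G_j=\lambda\sum_iw_j(x_i)$, where the $w_j$ are the monomials of degrees $1,\dots,N$ in the components of a bounded continuous injective map on $\R^3$.

Finally, let $\K=\C$, $n=1$, $I=(0,\infty)$, and
$$
\rho(u)=\frac1\pi\,\frac{\gamma u}{(u^2-u_0^2)^2+\gamma^2u^2},\qquad \gamma,u_0>0 .
$$
Then $y(t)$ is the position of a damped quantum harmonic oscillator. The choice $F=U$ gives the quantum Langevin equation with the additional potential $U$, as in \cite{Ma}.

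\begin{corollary}\label{osc}
This model returns to equilibrium for every real $U$ that is the Fourier transform of a finite complex measure with a finite second moment.
\end{corollary}

\subsection{Motivation and history of the problem}
One of the motivations in \cite{BS} is the stability of a molecule in a noisy environment. For classical Markov noise, Pillet proved the absence of bound states and asymptotic completeness \cite{P1,P2}. Beceanu--Soffer \cite{BS} obtained averaged dispersive and Strichartz estimates and treated a small Hartree term. The noise need not be weak in these works. A classical Gaussian noise is the formal limit $\beta\to0$, with $S$ fixed, of the one considered here, since the commutator of $y(t)$ and $y(s)$ then vanishes. At finite temperature the bath also produces friction, and the known results are perturbative.

Jak\v si\'c--Pillet \cite{JP1} reduced return to equilibrium to the spectral analysis of $L$ and proved it for the spin-boson model at small coupling. Their result was extended by Bach--Fr\"ohlich--Sigal \cite{BFS}, Derezi\'nski--Jak\v si\'c \cite{DJ}, Fr\"ohlich--Merkli \cite{FM1}, and De Roeck--Kupiainen \cite{DK}. All of them assume small coupling and a Fermi golden rule condition. K\"onenberg--Merkli--Song \cite{KMS} proved ergodicity of the spin-boson model at arbitrary coupling when the tunneling $\Delta$ is small. M\o ller \cite{Mo} studied the Liouvillean at arbitrary coupling by commutator methods. For the oscillator, return to equilibrium is known for small anharmonic terms \cite{Ma,FL}. For classical Hamiltonian systems coupled to a bath, a non-perturbative theorem was proved in \cite{JP2}.

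Thermal ionization was established by Fr\"ohlich--Merkli \cite{FM2} for idealized atoms, by Fr\"ohlich--Merkli--Sigal \cite{FMS} with a regularized interaction, and by Hasler--Siebert \cite{HS} for short-range potentials. These papers show that there is no stationary normal state when the coupling is small.

To our knowledge, neither half of Theorem \ref{main} was known without a small parameter, outside exactly solvable models.

\subsection{Notations}
Inner products are antilinear in the first argument, and $[a(h),a^*(g)]=\langle h,g\rangle$. The number operator on $\mc F$ is $\hat N$, and $\HH^1\subset\HH$ is the domain of $\hat N^{1/2}$. The singular subspace of $L$, which includes its eigenvectors, is $\HH_s$. We write $\vee$ for the von Neumann algebra generated by a family of algebras. For both types of coupling, the \textbf{forces} are the bounded self-adjoint operators $G_j=\partial_jF(y)\in\M$. For $A\in\M$ and $f\in L^1(\R)$ we put $A_f=\int f(t)\tau_t(A)\,dt$.

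\subsection{Conditions on the potential}
The boundedness of the forces cannot simply be dropped. A harmonic oscillator that is weakly coupled through $G=x$ keeps an undamped normal mode if its frequency lies outside $\ov I$.

The system sees the bath through finitely many field operators with a nondegenerate spectral density. We do not treat general operator-valued form factors, such as $e^{ik\cdot x}$, which are allowed at small coupling in \cite{BFS,DJ,HS}. We obtain no rate of convergence, and so no analogue of the Strichartz estimates of \cite{BS}. For $N$ electrons, Corollary \ref{atom} says that at least one of them escapes, not that all do.

\subsection{Outline of proofs}
The bath has incoming and outgoing asymptotic fields. The proof consists of three statements about them.

First, every $\Psi\in\HH_s$ is a vacuum for both fields. For eigenvectors this is a classical observation \cite{HK,DG}. For singular continuous vectors we deduce it from the F.~and M.~Riesz theorem.

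Second, the two fields together generate $\M$. Their difference gives the part of the force with frequencies in $\Sigma$. To reach the other frequencies we displace one of the fields, which amounts to driving the system by a classical signal. We expand the response in retarded functions, as in \cite{GLZ}. Causality and the edge-of-the-wedge theorem show that the missing part of the response is polynomial in the signal. It is also bounded, hence constant.

Third, a vacuum satisfies the KMS relation for the corresponding field. When this relation is written in terms of the commutant, it is preserved under products. Hence a common vacuum is an equilibrium state for all of $\M$, and there is at most one such state.

The first step plays the part of Pillet's observation that a non-decaying state must be insensitive to the noise. The third is related to the derivation of the KMS condition from stability in \cite{HKT}. Conditions like Assumption \ref{irr} are familiar from Markovian master equations \cite{Sp}.

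\section{Proofs}
\subsection{The dynamics}

\begin{lemma}\label{dyn}
The operators $H$, $L_0+F(y)$ and $L$ are essentially self-adjoint on the finite-particle vectors in the domain of $H_0$, respectively $L_0$. Their unitary groups preserve $\HH^1$. For $h\in\mathfrak h$, on $\HH^1$,
\begin{equation}\label{field}
e^{itL}a(h_{-t})e^{-itL}=a(h)-i\int_0^te^{isL}Z_h(s)e^{-isL}\,ds,
\end{equation}
where $Z_h(s)=\sum_j\big(\langle h_{-s},g_j\rangle G_j-\langle h_{-s},g_j^\dagger\rangle JG_jJ\big)$.
\end{lemma}

\begin{proof}
In case (B) the perturbations are bounded on $\HH$. They are also bounded on $\HH^1$, because $e^{i\eta\cdot y}$ has norm $\les1+|\eta|$ there. The first two claims follow.

In case (L) the free operators commute with $\hat N$. The perturbations map the $m$-particle subspace to the $(m\pm1)$-particle subspaces, with norm $\les\sqrt{m+1}$. The components $\Psi_m$ of a deficiency vector therefore satisfy
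$$
\sum_{l\le m}\|\Psi_l\|^2\les\sqrt{m+1}\,\|\Psi_m\|\|\Psi_{m+1}\| .
$$
Since $\sum\|\Psi_m\|\|\Psi_{m+1}\|<\infty$ and $\sum (m+1)^{-1/2}=\infty$, we get $\Psi=0$. On finite-particle vectors the Dyson series converges in the graph norm of every power of $\hat N$. Along such solutions $|\partial_t\langle\hat N\rangle|\les\langle\hat N+1\rangle$, which gives the invariance of $\HH^1$.

Finally, $[a(h_{-s}),F(y)-JF(y)J]=Z_h(s)$ as forms on $\HH^1$. Differentiation in the interaction picture gives \eqref{field}.
\end{proof}

By \cite[Section 3]{DJP}, the essential self-adjointness in Lemma \ref{dyn} implies that $e^{itL}$ is the standard implementation of $\tau_t$. That is, it implements $\tau_t$ on $\M$, commutes with $J$, and preserves the natural cone. In particular, every stationary normal state is given by a vector in $\ker L$.

\subsection{Asymptotic fields}
Let $\D$ be the space of functions $h=S^{-1/2}\chi$ with $\chi\in C_c^\infty(\Sigma;\C^n)$. These functions are bounded. The space $\D$ is dense in $\mathfrak h$ and invariant under $h\mapsto h_t$ and $h\mapsto h^\dagger$. We have
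$$
\langle h_{-t},g_j\rangle=\int e^{itu}\ov{\chi_j(u)}\,du,\qquad g_j^\dagger=e^{-\beta u/2}g_j ,
$$
so $\|Z_h(t)\|$ decays faster than any power of $t$. For $h\in\D$ define
$$
a_\pm(h)=a(h)-i\int_0^{\pm\infty}e^{isL}Z_h(s)e^{-isL}\,ds .
$$
Let $\phi_\pm(h)$ be the closure of $a_\pm(h)+a_\pm(h)^*$. It is a bounded self-adjoint perturbation of $\phi(h)$. Put $W_\pm(h)=e^{i\phi_\pm(h)}$. By \eqref{field},
$$
W_\pm(h)=\lim_{t\to\pm\infty}e^{itL}W(h_{-t})e^{-itL}
$$
in norm. Hence each of the families $W_+$ and $W_-$ satisfies the Weyl relations, and
\begin{equation}\label{cov}
e^{itL}W_\pm(h)e^{-itL}=W_\pm(h_t),\qquad JW_\pm(h)^*J=W_\pm(h^\dagger).
\end{equation}
Likewise $e^{itL}a_\pm(h)e^{-itL}=a_\pm(h_t)$ on $\HH^1$.

Now let $\D_R=\D\cap\mathfrak k$. An element of $\mathfrak k$ is determined by its restriction to $I$, which is an arbitrary $L^2$ function. So $\D_R$ is dense in $\mathfrak k$, and the $W(h)$ with $h\in\D_R$ generate $\M_R$. To $h\in\D_R$ we attach the \textbf{signal} $r:\R\to\R^n$,
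\begin{equation}\label{signal}
r_j(t)=2\im\langle h_{-t},g_j\rangle=-i\int e^{itu}(1-e^{-\beta u})\ov{\chi_j(u)}\,du .
\end{equation}
By this formula, the signals are exactly the real Schwartz functions with $\widehat r\in C_c^\infty(\Sigma;\C^n)$.

For $h\in\D_R$ we have $W_\pm(h)\in\M$. The numbers $\langle h_{-s},g_j^\dagger\rangle$ are real, so \eqref{field} gives
\begin{equation}\label{phi}
\tau_t(\phi(h_{-t}))=\phi(h)+\int_0^tr(s)\cdot\tau_s(G)\,ds,\qquad
\phi_\pm(h)=\phi(h)+\int_0^{\pm\infty}r(s)\cdot\tau_s(G)\,ds .
\end{equation}
We also have $W(h_{-t})\,y\,W(h_{-t})^*=y-r(t)$. Differentiating in the interaction picture, we find that $\tau_t(W(h_{-t}))=Q_r(t)W(h)$, where
\begin{equation}\label{Q}
\partial_tQ_r(t)=i\,\tau_t\big(F(y)-F(y-r(t))\big)Q_r(t),\qquad Q_r(0)=1 .
\end{equation}
The generator in \eqref{Q} is bounded and self-adjoint, with norm $\les|r(t)|$. Consequently
\begin{equation}\label{drive}
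W_\pm(h)G_jW_\pm(h)^*=Q_r(\pm\infty)\,\partial_jF(y-r(0))\,Q_r(\pm\infty)^{-1}.
\end{equation}

\subsection{Spectral analysis}
The F.~and M.~Riesz theorem states that a finite complex measure on $\R$ is absolutely continuous if its Fourier transform vanishes on a half-line. The same holds if the transform is only square integrable on a half-line. Indeed, subtract an $L^2$ function with the same transform there, and divide by $\lambda+i$ or $\lambda-i$. For one choice of sign this gives a finite measure whose transform vanishes on that half-line.

\begin{proposition}\label{vac}
If $\Psi\in\HH_s$ and $h\in\D$, then $\langle\Psi,W_\pm(h)\Psi\rangle=e^{-\|h\|^2/2}\|\Psi\|^2$ for both signs.
\end{proposition}

\begin{proof}
We treat the sign $+$; for the other sign reverse time. Let $\Phi,\Xi\in\HH^1$. By Plancherel's theorem,
$$
\int_\R\|a(h_t)\Phi\|^2\,dt\le2\pi\|h\|_\infty^2\|\hat N^{1/2}\Phi\|^2 .
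$$
Since $Z_{h_t}(s)=Z_h(s-t)$, we also have
$$
\|a_+(h_t)-a(h_t)\|\le\int_{-t}^\infty\|Z_h(s)\|\,ds ,
$$
and this decays rapidly as $t\to-\infty$. Therefore
$$
\langle a_+(h)^*\Xi,e^{-itL}\Phi\rangle=\langle e^{itL}\Xi,a_+(h_t)\Phi\rangle
$$
is square integrable on $(-\infty,0)$. So the spectral measure of $L$ for the pair $a_+(h)^*\Xi$, $\Phi$ is absolutely continuous. As $\Phi$ ranges over a dense set, $a_+(h)^*\Xi$ is orthogonal to $\HH_s$.

The space $\HH^1$ is a core for $a_+(h)^*$. Hence $\Psi$ belongs to the domain of $a_+(h)$, which is $D(\phi_+(h))\cap D(\phi_+(ih))$, and $a_+(h)\Psi=0$. The operators $W_+(zh)$, $z\in\C$, form a regular representation of the Weyl relations with one degree of freedom, and $a_+(h)$ is its annihilation operator. The claim follows from the Stone--von Neumann theorem.
\end{proof}

\subsection{Irreducibility}
From now on Assumption \ref{irr} is in force. It enters only through the next lemma. We use Borchers' theorem \cite[Theorem 3.2.46]{BR}: if $K$ is bounded below and conjugation by $e^{itK}$ preserves a von Neumann algebra, then the resulting automorphisms are implemented by a unitary group inside that algebra.

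\begin{lemma}\label{gen}
The only $\tau$-invariant von Neumann algebra $\mc N$ with $\M_R\subset\mc N\subset\M$ is $\M$.
\end{lemma}

\begin{proof}
In the first identity of \eqref{phi} both field operators are affiliated with $\mc N$. Their difference is bounded, so it belongs to $\mc N$. Differentiating at $t=0$ gives $r(0)\cdot G\in\mc N$. Since $r(0)\in\R^n$ is arbitrary, $\partial_jF(y)\in\mc N$ for all $j$.

Conjugation by the $W(h)$ translates $y$ by arbitrary vectors, and the spectral projections of $y$ lie in $\M_R$. So for $b\in\R^n$ and $\epsilon>0$ the algebra $\mc N$ contains
$$
\sum_{l\in\mathbb Z^n}\partial_jF(y+b-\epsilon l)\,\one_{\epsilon l+[0,\epsilon)^n}(y).
$$
This converges in norm to $\partial_jF(b)$ as $\epsilon\to0$. Since $F(0)=0$, it follows that $F(b)\in\mc N$ for all $b$, and that $F(y)$ is affiliated with $\mc N$.

The operator $H-F(y)$ agrees with $H_0$ on a core of $H_0$. By Trotter's formula, conjugation by $e^{itH_0}$ preserves $\mc N$. Thus $\mc N$ contains
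$$
\mc N_0=\{e^{itK}F(b)e^{-itK}:t\in\R,\ b\in\R^n\}''\subset\mc B(\K).
$$
Let $v_t\in\mc N_0$ be the group given by Borchers' theorem. Then $v_t^*e^{itK}$ commutes with all $F(b)$ and all $e^{isK}$, so it is a scalar. Hence $e^{itK}\in\mc N_0$. By Assumption \ref{irr} again, $\mc N_0=\mc B(\K)$.
\end{proof}

\subsection{The algebra of asymptotic fields}
Let $\A\subset\M$ be the von Neumann algebra generated by $W_+(h)$ and $W_-(h)$, $h\in\D_R$. It is $\tau$-invariant by \eqref{cov}. In this subsection we prove that $\A=\M$.

By \eqref{phi}, the difference $\phi_+(h)-\phi_-(h)=\int r(t)\cdot\tau_t(G)\,dt$ is bounded, so it belongs to $\A$. Taking linear combinations, we get
\begin{equation}\label{band}
(G_j)_f\in\A\qquad\text{whenever }\widehat f\in C_c^\infty(\Sigma).
\end{equation}
We shall use the following consequence of the edge-of-the-wedge theorem \cite[Chapter 2]{SW}.

\smallskip\noindent
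(U) \emph{A tempered distribution on $\R^m$ that is supported in a closed orthant, and whose Fourier transform vanishes on a nonempty open set, is zero.}

\begin{lemma}\label{response}
For $h\in\D_R$ and both signs, $W_\pm(h)G_jW_\pm(h)^*-G_j\in\A$.
\end{lemma}

\begin{proof}
We treat the sign $+$; the other is the same with the half-lines exchanged. Fix $j$, and denote the right-hand side of \eqref{drive} by $T(r)$. It is defined for every real Schwartz function $r$, whether or not $r$ is a signal. It depends only on the restriction of $r$ to $[0,\infty)$, and
\begin{equation}\label{bounded}
\|T(r)\|\le\sup_b\|\partial_jF(b)\| .
\end{equation}

Suppose first that $F$ is of type (L), or that $\mu$ has all exponential moments. Then $F(y)-F(y-z)$ is a norm-entire function of $z\in\C^n$ that vanishes at $z=0$. The Dyson series for \eqref{Q} shows that $\zeta\mapsto T(\zeta r)$ extends to an entire function,
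$$
T(\zeta r)=G_j+\sum_{m\ge1}\zeta^mT_m(r,\dots,r).
$$
Here $T_m$ is symmetric and $m$-linear, with
$$
\|T_m(r^1,\dots,r^m)\|\le C_m\prod_i\big(\|r^i\|_{L^1}+\|r^i\|_{L^\infty}\big).
$$
We regard $T_m$ as an $\M$-valued tempered distribution $T_m(s_1,\dots,s_m)$ with $n^m$ components. It is supported in $[0,\infty)^m$.

Let $\delta$ be a normal linear functional on $\M$ that vanishes on $\A$, and put
$$
\Theta_m(t,s)=\delta\big(\tau_t(T_m(s))\big),\qquad (t,s)\in\R\times\R^m .
$$
Let $r$ be the signal of $h\in\D_R$. The signal of $h_{-t}$ is then $r(t+\cdot)$. If $\widehat f\in C_c^\infty(\Sigma)$, then \eqref{cov}, \eqref{drive} and \eqref{band} give
$$
\int f(t)\,\tau_t\big(T(r(t+\cdot))\big)\,dt=W_+(h)(G_j)_fW_+(h)^*\in\A .
$$
Apply $\delta$, take the part of degree $m$ in $r$, and polarize. We find that $\Theta_m$ vanishes on the test functions
$$
f(t)\,r^1(t+s_1)\otimes\dots\otimes r^m(t+s_m)
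$$
whenever $f,r^1,\dots,r^m$ have Fourier transforms in $C_c^\infty(\Sigma)$. In other words, $\widehat\Theta_m(\lambda,u)$ vanishes on the open set
$$
\{(\lambda,u):\ u_1,\dots,u_m\in\Sigma,\ \ \lambda-u_1-\dots-u_m\in\Sigma\}.
$$

Let $\Sigma_{m+1}$ be the set of sums of $m+1$ elements of $\Sigma$. Each point of $\Sigma_{m+1}$ has a neighborhood $O$ such that $\widehat\Theta_m$ vanishes on $O\times O'$ for some nonempty open $O'\subset\R^m$. Integrate $\Theta_m$ in $t$ against a function with frequencies in $O$, and apply (U) in the variable $s$. This shows that
\begin{equation}\label{gap}
\widehat\Theta_m=0\quad\text{on }\Sigma_{m+1}\times\R^m .
\end{equation}

The set $\Sigma$ contains a pair of intervals $\pm(c-\epsilon,c+\epsilon)$. Hence $\Sigma_m$ contains an interval of radius $m\epsilon$ centered at $0$ or at $c$, and so contains any given compact set once $m$ is large. Now take any $f$ with $\widehat f\in C_c^\infty(\R)$. By \eqref{gap}, the entire function
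$$
\zeta\longmapsto\delta\big(T(\zeta r)_f\big)
$$
has only finitely many nonzero Taylor coefficients. By \eqref{bounded} it is bounded on $\R$. It is therefore constant. Letting $f$ run through an approximate identity, we obtain $\delta(T(r)-G_j)=0$. Since $\delta$ was arbitrary, $T(r)-G_j\in\A$.

In the remaining case $I=(0,\infty)$ and $\mu$ has a finite second moment. The norm derivative $T_1$ still exists, and the proof of \eqref{gap} applies with $m=1$. Now $\Sigma_2=\R$, so $T_1(r)\in\A$. For real $\zeta$, the derivative of $W_+(\zeta h)G_jW_+(\zeta h)^*$ is $W_+(\zeta h)T_1(r)W_+(\zeta h)^*\in\A$. Integrating over $[0,1]$ finishes the proof.
\end{proof}

\begin{proposition}\label{all}
$\A=\M$.
\end{proposition}

\begin{proof}
The set of $A\in\A$ with $[G_j,A]\in\A$ is a $\sigma$-weakly closed $*$-algebra. By Lemma \ref{response} it contains the generators of $\A$. So $i[G_j,\cdot\,]$ is a derivation of $\A$. Every derivation of a von Neumann algebra is inner, by the Kadison--Sakai theorem \cite{Sa}. Hence
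$$
G_j=G_j^0+G_j^\perp,\qquad G_j^0\in\A,\quad G_j^\perp\in\A'\cap\M ,
$$
with both terms self-adjoint. Let $\mc I\subset\A'\cap\M$ be the von Neumann algebra generated by all $\tau_t(G_j^\perp)$.

For $h\in\D_R$ with signal $r$, put
$$
B_h=\int_0^\infty r(s)\cdot\tau_s(G^\perp)\,ds\in\mc I .
$$
By \eqref{phi}, the self-adjoint operator $\phi(h)+B_h$ differs from $\phi_+(h)$ by an element of $\A$. It is therefore affiliated with $\A$ and commutes with $B_h$. So
\begin{equation}\label{split}
W(h)=X_h\,e^{-iB_h},\qquad X_h=e^{i(\phi(h)+B_h)}\in\A .
\end{equation}
Thus $\A\vee\mc I$ contains $\M_R$. It is $\tau$-invariant, and Lemma \ref{gen} gives $\A\vee\mc I=\M$. Since $\M$ is a factor, $\A\cap\mc I=\C$.

The group commutator of $W(h)$ and $W(h')$ is a scalar. By \eqref{split}, the group commutator of $e^{-iB_h}$ and $e^{-iB_{h'}}$ lies in $\A\cap\mc I$, so it is a scalar too. Replace $h,h'$ by $\zeta h,\zeta h'$ and expand to second order in $\zeta$. This shows that $[B_h,B_{h'}]$ is a scalar. A commutator of bounded operators cannot be a nonzero scalar, so $[B_h,B_{h'}]=0$.

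It follows that the Fourier transform of the bounded function
$$
(s,s')\longmapsto\one_{s,s'\ge0}\,[\tau_s(G_i^\perp),\tau_{s'}(G_j^\perp)]
$$
vanishes on $\Sigma\times\Sigma$. By (U), applied to matrix elements, the function is zero. Applying $\tau_t$, we see that the commutators vanish for all real $s,s'$. So $\mc I$ is abelian and commutes with $\A\vee\mc I=\M$. Hence $\mc I=\C$ and $\A=\M$.
\end{proof}

\subsection{The KMS condition}
A normal state $\omega$ is $(\tau,\beta)$-KMS if $\omega(B\tau_{i\beta}(A))=\omega(AB)$ for all $A,B$ in some $\sigma$-weakly dense, $\tau$-invariant $*$-algebra of entire elements \cite[Definition 5.3.1]{BR}.

\begin{proposition}\label{kms}
Every unit vector $\Psi\in\HH_s$ defines a $(\tau,\beta)$-KMS state on $\M$.
\end{proposition}

\begin{proof}
Let $\A_0$ be the unital algebra generated by the operators $W_\pm(h)_f$ with $h\in\D_R$ and $\widehat f\in C_c^\infty(\R)$. It is a $*$-algebra of entire elements, invariant under $\tau_z$ for all $z\in\C$. By Proposition \ref{all} it is $\sigma$-weakly dense in $\M$. For $A\in\A_0$ put
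$$
\widetilde A=J\tau_{i\beta/2}(A^*)J\in\M' .
$$
This map is linear and reverses products. We claim that
\begin{equation}\label{tomita}
A\Psi=\widetilde A\Psi\qquad\text{for all }A\in\A_0 .
\end{equation}

Fix a sign. By Proposition \ref{vac} and the Weyl relations, the map $W(h)\Omega_R\mapsto W_\pm(h)\Psi$, $h\in\D$, extends to an isometry $\mc F\to\HH$. For $h\in\D_R$ we have $h^\dagger=e^{-\beta u/2}h$ and $\|h^\dagger\|=\|h\|$. Hence $W(h^\dagger)\Omega_R=e^{-\beta L_R/2}W(h)\Omega_R$, and a shift of contour gives
$$
\int f(t)W(h_t)\Omega_R\,dt=\int f(t+i\beta/2)W(h_t^\dagger)\Omega_R\,dt .
$$
Apply the isometry and use \eqref{cov}. The result is \eqref{tomita} for $A=W_\pm(h)_f$. If \eqref{tomita} holds for $A$ and $B$, then
$$
AB\Psi=A\widetilde B\Psi=\widetilde BA\Psi=\widetilde B\widetilde A\Psi=\widetilde{AB}\Psi .
$$
This proves the claim.

Finally let $A,B\in\A_0$ and $A_1=\tau_{i\beta}(A)$. Then $(\widetilde{A_1})^*=J\tau_{i\beta/2}(A)J=\widetilde{A^*}$. Therefore
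$$
\langle\Psi,BA_1\Psi\rangle=\langle\Psi,\widetilde{A_1}B\Psi\rangle=\langle\widetilde{A^*}\Psi,B\Psi\rangle=\langle\Psi,AB\Psi\rangle .\qedhere
$$
\end{proof}

\subsection{The equilibrium weight}
To treat both cases of Theorem \ref{main} at once, we use a Gibbs weight that may be infinite. We need the following facts of modular theory; see \cite{Co} and \cite[Chapters VIII and IX]{Ta}.

The space $\HH$ is the GNS space of the weight $\tr\otimes\,\omega_R$, whose modular operator is $e^{-\beta L_R}$. By Trotter's formula, $e^{-i\beta tH}e^{i\beta tL_R}$ belongs to $\M$, and it is a cocycle for the modular group. By Connes' converse theorem, it is the cocycle derivative of a faithful normal semifinite weight $\varphi$. The modular group of $\varphi$ is $\tau_{-\beta t}$, and its relative modular operator with respect to $\tr\otimes\,\omega_R$ is $e^{-\beta H}$. In particular,
\begin{equation}\label{weight}
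\varphi(CC^*)=\|e^{-\beta H/2}(C\otimes\Omega_R)\|^2\in[0,\infty],\qquad C\in\mathfrak S_2(\K).
\end{equation}
The GNS map $\Lambda$ of $\varphi$ is defined on $\mathfrak n=\{A\in\M:\varphi(A^*A)<\infty\}$. It has dense range in $\HH$ and satisfies
\begin{equation}\label{gns}
\Lambda(\tau_t(A))=e^{itL}\Lambda(A),\qquad AJ\Lambda(B)=JBJ\Lambda(A)\qquad(A,B\in\mathfrak n).
\end{equation}
A normal KMS state on a factor is faithful and has modular group $\tau_{-\beta t}$ \cite[Section 5.3.1]{BR}. Faithful normal semifinite weights on a factor with the same modular group are proportional. So every normal KMS state is a multiple of $\varphi$.

\begin{lemma}\label{finite}
Let $\mc G$ consist of the operators $M(\eta)$ in case \textup{(B)}, and of the operators $G_j/(1+\|G_j\|)$ in case \textup{(L)}. For $C\in\mathfrak S_2(\K)$,
\begin{equation}\label{dyson}
\varphi(CC^*)^{1/2}\les\sup\big\|e^{-s_0K}M_1e^{-s_1K}\cdots M_me^{-s_mK}C\big\|_{\mathfrak S_2},
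\end{equation}
where the supremum is over $m\ge0$, $M_i\in\mc G$, and $s_i\ge0$ with sum $\beta/2$. Every finite-rank operator on $\K$ belongs to $\mathfrak n$. Moreover, $\varphi(1)<\infty$ if and only if $\tr e^{-\beta K}<\infty$.
\end{lemma}

\begin{proof}
Let $\xi=C\otimes\Omega_R$. For real $z$,
$$
e^{izH}\xi=\sum_{m\ge0}(iz)^m\int_{\theta_i\ge0,\ \sum\theta_i=1}e^{iz\theta_0H_0}F(y)e^{iz\theta_1H_0}\cdots F(y)e^{iz\theta_mH_0}\xi\,d\theta ,
$$
and the simplex has volume $1/m!$. The integrand is a superposition, of total weight at most $c^m$, of vectors
$$
e^{iz\theta_0K}M_1\cdots M_me^{iz\theta_mK}C\ \otimes\ e^{iz\theta_0L_R}Y_1e^{iz\theta_1L_R}\cdots Y_m\Omega_R .
$$
Here each $Y_i$ is some $y_j$ in case (L), and some $e^{i\eta\cdot y}$ in case (B).

Both factors extend continuously to the strip $0\le\im z\le\beta/2$, and analytically to its interior. For the first factor this holds because $K$ is bounded below. For the second, in case (B), it is Araki's multiple-time analyticity theorem \cite{Ar}, which also bounds the norm by $\prod\|Y_i\|=1$. In case (L) we use Wick's theorem. The contractions are entries of $\int e^{iwu}S(u)\,du$, and the created one-particle vectors are $e^{iwu}g_j$, always with $0\le\im w\le\beta/2$. Both are uniformly bounded, because $S$ and $e^{-\beta u}S$ are integrable. The norm of the second factor is thus at most
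$$
c^m\sum_l\binom m{2l}(2l-1)!!\sqrt{(m-2l)!}\le(2c)^m\sqrt{m!}.
$$
So the series converges locally uniformly in the closed strip. It follows that $\xi\in D(e^{-\beta H/2})$ and that $e^{-\beta H/2}\xi$ is the sum at $z=i\beta/2$. With \eqref{weight}, this proves \eqref{dyson}.

The right-hand side of \eqref{dyson} is $\les\|C\|_{\mathfrak S_2}$, which proves the second claim. By H\"older's inequality for Schatten norms it is also at most $(\tr e^{-\beta K})^{1/2}\|C\|$. Letting $C$ increase to $1$ through finite-rank projections, we get $\varphi(1)\les\tr e^{-\beta K}$.

Conversely, let $C$ be the projection on a unit vector $v\in D(K)$. By \eqref{weight} and Jensen's inequality,
$$
\varphi(C)\ge e^{-\beta\langle\xi,H\xi\rangle}\ge e^{-\beta(\langle v,Kv\rangle+c)},
$$
with $c$ independent of $v$. Sum over an orthonormal basis in which each vector has $K$-spectrum in an interval of length one. This gives $\varphi(1)\gtrsim\tr e^{-\beta K}$.
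\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\tr e^{-\beta K}=\infty$. Then $\varphi(1)=\infty$, so there is no normal KMS state. By Proposition \ref{kms}, $\HH_s=\{0\}$. In particular $\ker L=\{0\}$, so there is no stationary normal state.

Suppose that $\tr e^{-\beta K}<\infty$. Then $\omega_\beta=\varphi/\varphi(1)$ is the unique normal KMS state. Its vector $\Omega=\Lambda(1)/\|\Lambda(1)\|$ is cyclic and belongs to $\ker L\subset\HH_s$. By Proposition \ref{kms}, $\langle\Psi,A\Psi\rangle=\|\Psi\|^2\omega_\beta(A)$ for all $\Psi\in\HH_s$ and $A\in\M$. Polarization gives
$$
\langle\Psi,A\Omega\rangle=\langle\Psi,\Omega\rangle\,\omega_\beta(A).
$$
So a vector of $\HH_s$ that is orthogonal to $\Omega$ is orthogonal to $\M\Omega$, and must vanish. Hence $\HH_s=\C\Omega$.

It remains to prove the limits. By \eqref{gns}, for $A,B\in\mathfrak n$,
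$$
\tau_t(A)J\Lambda(B)=JBJ\,e^{itL}\Lambda(A).
$$
By the Riemann--Lebesgue lemma, $e^{itL}\Lambda(A)$ converges weakly as $t\to\pm\infty$. The limit is $\omega_\beta(A)\Lambda(1)$ in case (i) and $0$ in case (ii). The vectors $J\Lambda(B)$ are dense and $\tau_t(A)$ is uniformly bounded. Hence, $\sigma$-weakly,
\begin{equation}\label{limit}
\tau_t(A)\to\omega_\beta(A)\ \text{ in case (i)},\qquad\tau_t(A)\to0\ \text{ in case (ii)},\qquad A\in\mathfrak n .
\end{equation}
In case (i), $\mathfrak n=\M$, and we obtain \eqref{rte}. In case (ii), $\mathfrak n$ contains the finite-rank operators on $\K$, and \eqref{ion} follows by norm approximation.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{spin} and \ref{osc}]
If Assumption \ref{irr} fails, there is a conserved projection on $\K$ other than $0$ and $1$. This is incompatible with \eqref{rte}. If the assumption holds and $\dim\K<\infty$, Theorem \ref{main}(i) applies. In the spin-boson model the assumption holds because only scalars commute with both $\sigma_x$ and $\sigma_z$. For $\K=\C$ it holds trivially.
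\end{proof}

\begin{proof}[Proof of Corollary \ref{atom}]
Let $P$ be a projection that commutes with all $e^{itK}$ and all $F(b)$. Since the $F(b)$ separate points, they generate the algebra of all bounded multiplication operators on $\K$, which is maximal abelian. So $P=\one_E$ for a measurable set $E$. Also, $P$ preserves the form domain $H^1\cap\K$ of $K$. Testing on bump functions, symmetrized or antisymmetrized as needed, shows that $\one_E\in H^1_{loc}$ on the set where no two particles coincide. This set is connected, so $\one_E$ is constant. Thus Assumption \ref{irr} holds.

Distant translates of one bump function form an infinite orthonormal family with bounded energy. Hence $\tr e^{-\beta K}=\infty$, and Theorem \ref{main}(ii) applies.

Write $\one_R=\one_{|x|\le R}$. For Kato class potentials and $s>0$, the operator $e^{-sK}$ on $L^2(\R^d)$ has a nonnegative kernel and is bounded from $L^2$ to $L^\infty$ \cite{Si}. So $e^{-\beta K/2}\one_R$ is Hilbert--Schmidt. Its kernel dominates the absolute value of the kernel of $e^{-s_0K}M_1\cdots M_me^{-s_mK}\one_R$. Apply \eqref{dyson} to $C=\one_R\Pi$, where $\Pi$ increases to $1$ through finite-rank projections on $\K$. This gives $\varphi(\one_R)<\infty$. Hence $\one_R\in\mathfrak n$, and \eqref{limit} finishes the proof.

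We finally check that points are separated in the three examples. In the first, suppose that $V(x-b)-V(x)=V(x'-b)-V(x')$ for all $b$. Since $V$ vanishes at infinity, $V(x)=V(x')$. Then $x-x'$ is a period of $V$, so $x=x'$. In the second, the map $x\mapsto x(1+|x|^2/\ell^2)^{-1/2}$ is injective. In the third, $N$ points are determined up to order by their moments of degrees $1,\dots,N$.
\end{proof}

\end{document}
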